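\documentclass[10pt,leqno,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Question}{Question}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}
\begin{document}
\title{A sharp stability inequality\\ for the Yamabe constant of the three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $g_0$ be the unit round metric on $S^3$. Let $g$ be a Yamabe minimizer of scalar curvature $6$ in an arbitrary conformal class on $S^3$, and set $\delta=1-Y([g])/Y([g_0])$. We show that if $\delta$ is below a universal constant, then
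\[
\int_{S^3}|\Phi^*g-g_0|^2\,dv_{g_0}\le C\delta
\]
for some diffeomorphism $\Phi$, with $C$ universal. No further assumption is made on $g$, and the power of $\delta$ is optimal. For small $\delta$ the same bound holds for the inverse metric, and with any larger finite exponent in the integrand. Without a topological hypothesis stability fails completely: there are closed three-dimensional Yamabe minimizers of scalar curvature $6$ for which both $\delta$ and the diameter tend to zero.
\end{abstract}

\noindent{\sc key words:} Yamabe constant, quantitative stability, Green's function, Ricci flow

\setcounter{section}{-1}
\section{Introduction}

Once the equality case of a geometric inequality is known, one asks whether near equality forces closeness to it, and at what rate. For the Sobolev inequality the answer is due to Bianchi and Egnell~\cite{BE}: the deficit controls the square of the distance to the extremals. For inequalities involving scalar curvature the metric itself varies, and even the right notion of closeness is delicate. See, e.g., Lee, Naber and Neumayer~\cite{LNN}, Dong and Song~\cite{DS} on the positive mass theorem, and Allen, Bryden and Kazaras~\cite{ABK} and Hirsch and Zhang~\cite{HZ} on Llarull's theorem.

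Our subject is the inequality behind the solution of the Yamabe problem. On a closed connected three-manifold $(M,g)$ let
\[
Q_g(u)=\int_M\Big\{|\nabla u|^2+\frac18R_gu^2\Big\}\,dv_g,\qquad
Y(M,[g])=8\inf_{u\ne0}\frac{Q_g(u)}{\|u\|_{L^6}^2}.
\]
By Aubin~\cite{Au} and Schoen~\cite{Sc},
\begin{equation}\label{AS}
Y(M,[g])\le Y_0:=6(2\pi^2)^{2/3},
\end{equation}
with equality only if $(M,g)$ is conformal to the unit sphere $(S^3,g_0)$, and the infimum is always attained. We call $g$ a {\em normalized Yamabe metric} if $R_g\equiv6$ and the infimum is attained by $u\equiv1$. Every conformal class with $Y>0$ contains one. Its {\em deficit} is
\[
\delta=1-Y(M,[g])/Y_0 .
\]
The stability problem for \eqref{AS} is to estimate the distance from $g$ to $g_0$ in terms of $\delta$.

The topological side was settled by Bray and Neves~\cite{BN} and Akutagawa and Neves~\cite{AN}. Handles cannot be excluded, since $\delta$ can be arbitrarily small on $S^1\times S^2$ (Kobayashi~\cite{Ko}, Schoen~\cite{Sc2}). Stability of minimizers inside one fixed conformal class was proved by Engelstein, Neumayer and Spolaor~\cite{ENS}, with constants depending on the class.

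The closest earlier work is that of Mazurowski and Yao~\cite{MY2}. They proved that a scalar flat, asymptotically flat metric on $\R^3$ with almost Euclidean Sobolev constant is close to Euclidean space in the $d_p$ sense of \cite{LNN}. They deduced that a suitably normalized solution of the Yamabe equation on it is close to a standard bubble. This is a qualitative stability theorem for \eqref{AS} in stereographic projection. To our knowledge, no rate has been obtained.

\paragraph{Statement of the main results}
We solve the problem in dimension three with the optimal rate, on the whole manifold and without removing any set.

\begin{Theorem}[Main Result]\label{thmmain}
For every $\alpha\in[2,\infty)$ there are $\delta_\alpha,C_\alpha>0$ with the following property. Let $M$ be a closed connected three-manifold with $b_1(M)=0$, and let $g$ be a normalized Yamabe metric on $M$ with deficit $\delta\le\delta_\alpha$. Then there is a diffeomorphism $\Phi:S^3\to M$ such that
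\begin{equation}\label{main}
\int_{S^3}\Big\{|\Phi^*g-g_0|_{g_0}^\alpha+|(\Phi^*g)^{-1}-g_0^{-1}|_{g_0}^\alpha\Big\}\,dv_{g_0}\le C_\alpha\,\delta .
\end{equation}
\end{Theorem}

\begin{Remark}[Sharpness]\label{remsharp}
For $\alpha=2$ the right hand side of \eqref{main} cannot be replaced by $o(\delta)$. There are $c>0$ and normalized Yamabe metrics on $S^3$ with $0<\delta\to0$ such that $\int|\Phi^*g-g_0|^2dv_{g_0}\ge c\delta$ for every diffeomorphism $\Phi$.
\end{Remark}

An intermediate result is of independent interest. Recall that the Ricci flow of $g_0$ becomes extinct at time $1/4$.

\begin{Theorem}\label{thmflow}
There are universal constants $\delta_0,C>0$ such that, for $(M,g)$ as in Theorem~\ref{thmmain} with $\delta\le\delta_0$, the manifold $M$ is diffeomorphic to $S^3$ and the Ricci flow starting from $g$ shrinks to a round point at a time $T\in[\frac14-C\delta,\frac14]$.
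\end{Theorem}

The Yamabe metrics of small deficit on $S^1\times S^2$ found in \cite{Ko,Sc2} look like a round sphere with a thin handle. One might therefore expect stability to survive for $b_1>0$ in some weaker sense. It does not.

\begin{Theorem}\label{thmcollapse}
For every $\delta\in(0,1)$ there are closed connected three-manifolds with normalized Yamabe metrics $g_j$ of deficit $\delta$ such that $\operatorname{diam}(g_j)\to0$ and the first nonzero Laplace eigenvalue $\lambda_1(g_j)$ tends to infinity.
\end{Theorem}

Two points are left open.

\begin{Question}
For $\alpha>2$, can $\delta$ be replaced by $\delta^{\alpha/2}$ in \eqref{main}?
\end{Question}

\begin{Question}
Does \eqref{main} hold on $S^n$ for $n\ge4$?
\end{Question}

\paragraph{Outline of the proofs}
Section~\ref{secprelim} collects standard facts. The first half of the proof takes place in a stereographic projection of $M$, where we regard the reciprocal $\rho(p,q)=\rho_p(q)$ of the Green's function as a substitute for the distance.

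In {\em Section~\ref{secuniform}} we test the Yamabe quotient with a function built from two Green's functions. Together with an inequality of Munteanu and Wang~\cite{MW}, this shows that the Euclidean identities
\[
|\nabla\rho_q|=1,\qquad |\rho_p\nabla\rho_q-\rho_q\nabla\rho_p|=\rho(p,q)
\]
hold up to a small $L^3$ error, for all poles and at all scales. Test functions adapted to a monotonicity formula go back to \cite{BN}; harmonic functions were used for this purpose by Mazurowski and Yao~\cite{MY1}.

In {\em Section~\ref{secblowup}} we observe that, by the two identities, $q\mapsto\rho_q\nabla\rho_q(y)$ is almost an isometry into the tangent space at a typical point $y$. It follows that bounded solutions of elliptic equations converge to solutions on $\R^3$ as $\delta\to0$.

In {\em Section~\ref{secentropy}} we apply this to minimizers of Perelman's entropy. Besides approximate lower bounds, we obtain a logarithmic Sobolev inequality with {\em no error term}. To reach an exact inequality we blow up minimizers and conclude by coercivity, as in the work of Li and Ricciardi~\cite{LR} on sharp Sobolev inequalities. This exact inequality is the source of the rate, and it yields Theorem~\ref{thmflow}.

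In {\em Section~\ref{secenergy}} the bound on the extinction time gives a space-time $L^2$ estimate for the speed of the rescaled flow. A stopping time argument, modelled on the one in \cite{LNN}, turns it into \eqref{main}. Remark~\ref{remsharp} and Theorem~\ref{thmcollapse} are proved in the Appendix.

\paragraph{Notation}
Up to the Appendix, $(M,g)$ is as in Theorem~\ref{thmmain} and $\delta$ is small. The letters $C,c$ denote positive universal constants; any dependence is displayed. We pass to subsequences freely. We put $S=Y_0/8$ and $V=\operatorname{vol}(M,g)=2\pi^2(1-\delta)^{3/2}$.

\section{Preliminaries}\label{secprelim}

By the definition of $\delta$,
\begin{equation}\label{sob}
Q_g(u)\ge(1-\delta)S\|u\|_{L^6}^2\qquad\forall u\in H^1(M),
\end{equation}
with equality for constants. Let $L_g=-\Delta_g+\frac34$, and let $G_p=G(p,\cdot)$ solve $L_gG_p=4\pi\delta_p$.

\begin{Proposition}\label{propbasic}
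{\rm(i)} $\lambda_1(g)\ge3$.

{\rm(ii)} The heat kernel of $g$ satisfies $H_t\le Ct^{-3/2}$ for $0<t\le2$.

{\rm(iii)} $G\ge c$. For each $o\in M$ there is $x\ne o$ with $G(x,o)\le C$.
\end{Proposition}

\begin{proof}
Statement (i) is the second variation of \eqref{sob} at $u=1$, and (ii) follows from \eqref{sob} by Nash's argument \cite{Da}. Together they give $|H_t-V^{-1}|\le Ce^{-3t}$ for $t\ge1$. Hence $G=4\pi\int_0^\infty e^{-3t/4}H_t\,dt\ge c$. Finally, $\int G_o\,dv_g=16\pi/3$.
\end{proof}

A {\em stereographic projection} of $M$ is a manifold
\[
N=M\setminus\{x\},\qquad h=(bG_x)^4g,\qquad x\in M,\ b>0 .
\]
It is scalar flat, and its rescalings are again stereographic projections. Set
\[
\rho(p,q)=\rho_p(q)=\frac{b^2G_x(p)G_x(q)}{G(p,q)},\qquad \rho(p,p)=0,\qquad B(q,r)=\{\rho_q\le r\}.
\]
The sets $B(q,r)$ are compact, and $-\Delta_h(1/\rho_q)=4\pi\delta_q$. On $N$, gradients and volumes $|\cdot|$ refer to $h$. The flux of $1/\rho_q$ through its level sets is $4\pi$, so
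\begin{equation}\label{flux}
\int_{B(q,r)}|\nabla\rho_q|^2\,dv_h=\frac{4\pi}3r^3 .
\end{equation}
Let $k_r(t)=\frac1t-\frac3{2r}+\frac{t^2}{2r^3}$ for $0<t\le r$, and $k_r(t)=0$ for $t>r$. Then $\Delta_hk_r(\rho_q)=3r^{-3}|\nabla\rho_q|^2\mathbf 1_{B(q,r)}-4\pi\delta_q$. Hence every smooth $w$ satisfies
\begin{equation}\label{mean}
w(q)=\frac3{4\pi r^3}\int_{B(q,r)}w\,|\nabla\rho_q|^2\,dv_h-\frac1{4\pi}\int_N k_r(\rho_q)\,\Delta_hw\,dv_h .
\end{equation}
For compactly supported Lipschitz $f$ and every $p\in N$ we have
\begin{equation}\label{sobhardy}
(1-\delta)S\|f\|_{L^6}^2\le\int_N|\nabla f|^2,\qquad
\int_Nf^2|\nabla\log\rho_p|^2\le4\int_N|\nabla f|^2 .
\end{equation}
The first inequality is \eqref{sob}. The second is Hardy's inequality for the positive superharmonic function $1/\rho_p$. By a cutoff near $x$, both extend to locally Lipschitz $f$ with $f=O(1/G_x)$ at $x$.

Next we recall Perelman's entropy \cite{P1}. For $\tau>0$ and $\int\phi^2dv_g=(4\pi\tau)^{3/2}$, let
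\[
\W(g,\phi,\tau)=(4\pi\tau)^{-3/2}\int\big\{\tau(4|\nabla\phi|^2+R\phi^2)-\phi^2\log\phi^2-3\phi^2\big\}\,dv_g,
\]
and let $\mu(g,\tau)=\inf_\phi\W$. On a closed manifold there is a smooth positive minimizer \cite{Ro}. Along a Ricci flow, $\mu(g(t),\sigma-t)$ is nondecreasing in $t$. On $\R^3$ one has $\mu=0$. For a normalized Yamabe metric, the value of $\W$ at the constant function is
\[
\ell(\tau)+\tfrac32\log(1-\delta),\qquad\text{where}\quad \ell(\tau)=6\tau-3+\log\frac{2\pi^2}{(4\pi\tau)^{3/2}} .
\]
The minimum of $\ell$ is $\nu_0=\ell(1/4)=-0.234\ldots$, and $\nu_0+\frac1{200}<\ell(2/9)<0$.

By the sharp logarithmic Sobolev inequality on $S^3$ \cite{MuW}, for $\tau>1/6$ we have $\mu(g_0,\tau)=\ell(\tau)$ and only constants minimize. Monotonicity along the shrinking sphere shows that $\mu(g_0,\cdot)$ is nonincreasing on $(0,1/4)$. Thus
\begin{equation}\label{musphere}
\mu(g_0,\tau)\ge\ell(\max\{\tau,2/9\})\qquad\forall\tau>0 .
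\end{equation}

\section{Uniform estimate}\label{secuniform}

For points $p,q$ of a stereographic projection, define the functions
\[
e_q=\big||\nabla\rho_q|-1\big|,\qquad
e_{pq}=\big||\rho_p\nabla\rho_q-\rho_q\nabla\rho_p|-\rho(p,q)\big| .
\]
Both vanish in Euclidean space.

\begin{Proposition}\label{propuniform}
For all $p,q\in N$ and $r,r'>0$,
\begin{equation}\label{uniform}
\int_{B(q,r)}e_q^3\,dv_h\le C\delta r^3,\qquad
\int_{B(p,r)\cap B(q,r')}e_{pq}^3\,dv_h\le C\delta\,(rr')^3 .
\end{equation}
Moreover, $U_q=(2/(1+\rho_q^2))^{1/2}$ satisfies
\begin{equation}\label{bubble}
\int_N|\nabla U_q|^2=S(2\pi^2)^{1/3},\qquad 2\pi^2\le\int_NU_q^6\le C .
\end{equation}
\end{Proposition}

The hypothesis $b_1(M)=0$ enters only through the next lemma, which is due to Munteanu and Wang~\cite{MW}; see also \cite{AMO}. We include a proof in the form needed here, based on Stern's identity \cite{St}.

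\begin{Lemma}\label{lemMW}
Let $p\ne q$ be points of $M$ and $s=\log(G_q/G_p)$. Then
\[
W(t):=\frac1{4\pi}\int_{\{s=t\}}|\nabla s|^2\,dA\le1\qquad\text{for a.e. }t\in\R .
\]
\end{Lemma}

\begin{proof}
The function $W$ is conformally invariant, and $W(t)\to1$ as $t\to\pm\infty$ by the behaviour of $G$ at its pole. We compute in the scalar flat metric $G_p^4g$, where $w=e^s$ is harmonic away from $q$.

Let $\Sigma_t=\{w=t\}$ be a regular level set. By the maximum principle, both $\{w>t\}\cup\{q\}$ and $\{w<t\}\cup\{p\}$ are connected. Since $b_1(M)=0$, it follows that $\Sigma_t$ is connected. Its Gauss curvature therefore satisfies $\int_{\Sigma_t}K\le4\pi$.

Where $\nabla w\ne0$, let $n=\nabla w/|\nabla w|$. The Bochner and Gauss equations give
\[
\frac{\Delta|\nabla w|}{|\nabla w|}=\frac{|\nabla^2w|^2}{2|\nabla w|^2}-K
\ge\frac34\frac{w_{nn}^2}{|\nabla w|^2}-K
\ge\frac{3w_{nn}}w-\frac{3|\nabla w|^2}{w^2}-K .
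\]
Put $\Psi(t)=\int_{\Sigma_t}|\nabla w|^2=4\pi t^2W(\log t)$. Since $\operatorname{div}(|\nabla w|\nabla w)=|\nabla w|w_{nn}$, the function $\Psi$ is locally absolutely continuous and $\Psi'=\int_{\Sigma_t}w_{nn}$.

We have $\Delta(|\nabla w|^2+\eps)^{1/2}\ge-|\Ric||\nabla w|$. So for $0\le\zeta\in C_c^\infty(0,\infty)$, Fatou's lemma gives
\[
\int\Psi\zeta''\,dt=\int|\nabla w|\,\Delta\zeta(w)\ge\int_{\{\nabla w\ne0\}}\zeta(w)\,\Delta|\nabla w| .
\]
By the coarea formula and Sard's theorem, $\Psi''\ge3\Psi'/t-3\Psi/t^2-4\pi$ in the sense of distributions. Equivalently, $(W-1)''\ge W-1$. The maximum principle gives $W\le1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propuniform}]
Let $p,q,s$ be as in Lemma~\ref{lemMW} and let $t_0\in\R$. On $(M,g)$ define
\[
\omega=\frac{G_pG_q}{G(p,q)},\qquad \Lambda=\frac{|\nabla s|}\omega,\qquad U=\big(\omega\sech(s-t_0)\big)^{1/2}.
\]
The function $U$ is Lipschitz on $M$. The function $\Lambda$ and the measure $U^6dv_g$ are conformally invariant, up to a shift of $t_0$. The field $G_p\nabla G_q-G_q\nabla G_p$ is divergence free away from the poles, whence
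\begin{equation}\label{flux2}
\int_{\{s=t\}}\omega|\nabla s|\,dA=4\pi .
\end{equation}
Since $U/G_p$ is a constant multiple of $(e^s\sech(s-t_0))^{1/2}$, we obtain
\[
Q_g(U)=\int_MG_p^2\Big|\nabla\frac U{G_p}\Big|^2dv_g
=\pi\int_\R(1-\tanh t)^2\sech t\,dt=\frac{3\pi^2}2=S(2\pi^2)^{1/3}.
\]
Let $I_k=\int\Lambda^kU^6dv_g$. Then \eqref{sob}, \eqref{flux2} and Lemma~\ref{lemMW} give, respectively,
\[
I_0\le2\pi^2(1-\delta)^{-3},\qquad I_2=4\pi\int_\R\sech^3t\,dt=2\pi^2,\qquad I_3\le2\pi^2 .
\]
Now $|\Lambda-1|^3\le(\Lambda-1)^2(2\Lambda+1)=2\Lambda^3-3\Lambda^2+1$. Therefore
\begin{equation}\label{key}
\int_M|\Lambda-1|^3U^6\,dv_g\le I_0-2\pi^2\le C\delta .
\end{equation}

It remains to read \eqref{key} in $(N,h)$. For the poles $x,q$ and a suitable $t_0$,
\[
\Lambda=|\nabla\rho_q|,\qquad U^6dv_g=\Big(\frac{2r}{r^2+\rho_q^2}\Big)^3dv_h .
\]
This gives the first estimate in \eqref{uniform} and, for $r=1$, it gives \eqref{bubble}. For distinct poles $p,q\in N$, any $\lambda>0$ and a suitable $t_0$,
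\[
\Lambda=\frac{|\rho_p\nabla\rho_q-\rho_q\nabla\rho_p|}{\rho(p,q)},\qquad
U^6dv_g=\Big(\frac{2\lambda\rho(p,q)}{\rho_p^2+\lambda^2\rho_q^2}\Big)^3dv_h .
\]
The choice $\lambda=r/r'$ gives the second estimate in \eqref{uniform}.
\end{proof}

\begin{Corollary}\label{corvol}
For all $q\in N$ and $r>0$,
\[
\int_{B(q,r)}\big||\nabla\rho_q|^2-1\big|\le C\delta^{1/3}r^3,\qquad
\Big||B(q,r)|-\frac{4\pi}3r^3\Big|\le C\delta^{1/3}r^3 .
\]
\end{Corollary}

\begin{proof}
Let $B=B(q,r)$. Since $1\le2|\nabla\rho_q|^2+2e_q^2$, we get $|B|\le Cr^3+Cr^2|B|^{1/3}$ from \eqref{flux} and \eqref{uniform}. So $|B|\le Cr^3$. Now use $||\nabla\rho_q|^2-1|\le2e_q+e_q^2$, H\"older's inequality and \eqref{flux}.
\end{proof}

\section{Blowup analysis}\label{secblowup}

Consider a sequence $(M_i,g_i)$ with deficits $\delta_i\to0$, arbitrary stereographic projections $(N_i,h_i)$, and arbitrary points $o_i\in N_i$.

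\begin{Proposition}[Convergence]\label{propconv}
{\rm(i)} There are $r_i\to\infty$ and Borel maps $F_i:B(o_i,r_i)\to\R^3$ with $F_i(o_i)=0$ such that
\[
\sup_{p,q}\big||F_i(p)-F_i(q)|-\rho(p,q)\big|\to0,\qquad (F_i)_*dv_{h_i}\rightharpoonup dz .
\]

{\rm(ii)} Let $w_i\in C^\infty(N_i)$, with $w_i$ and $\Delta_{h_i}w_i$ uniformly bounded. Along a subsequence there is a bounded continuous function $w$ on $\R^3$ such that $w_i-w\circ F_i\to0$ uniformly on $B(o_i,r)$ for each $r$, and
\[
(F_i)_*\big(\Delta_{h_i}w_i\,dv_{h_i}\big)\rightharpoonup\Delta w .
\]
\end{Proposition}

We do not yet know any triangle inequality for $\rho$. The first step is to show that balls with nearby centres overlap.

\begin{Lemma}\label{lemoverlap}
For each $\eta>0$ there is $\Theta$ such that, if $\delta\le\delta(\eta)$ and $\rho(o,p)\le1$, then $|B(o,1)\setminus B(p,\Theta)|\le\eta$.
\end{Lemma}

\begin{proof}
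Let $\mathbb P$ be the probability measure proportional to $U_o^6dv_h$, and let $\beta(t)=\mathbb P(\rho_p>t)$. Since $U_o\ge1$ on $B(o,1)$, by \eqref{bubble} it suffices to find $\Theta$ with $\beta(\Theta)\le\eta$, for any given $\eta<1/2$.

For $m\ge1$ and $t>0$ put $\theta=\frac\pi2\min\{1,m^{-1}\log_+(\rho_p/t)\}$. By Hardy's inequality,
\[
\int|\nabla(U_o\cos\theta)|^2+\int|\nabla(U_o\sin\theta)|^2\le\Big(1+\frac{\pi^2}{m^2}\Big)\int|\nabla U_o|^2 .
\]
Applying the Sobolev inequality in \eqref{sobhardy} to both terms and using \eqref{bubble}, we find
\begin{equation}\label{nosplit}
(1-\beta(t))^{1/3}+\beta(e^mt)^{1/3}\le\frac{1+\pi^2m^{-2}}{1-\delta}.
\end{equation}

Next let $r\ge1$, $t\ge2r+2$ and $Z=\{\rho_o\le r,\ t<\rho_p\le e^mt\}$. The triangle inequality in the tangent space gives
\[
\rho_p(1-e_o)\le\rho_p|\nabla\rho_o|\le\rho_o(1+e_p)+\rho(o,p)+e_{op}.
\]
Thus $\frac12\le e_o+(re_p+e_{op})/t$ on $Z$. Cubing and using \eqref{uniform}, we get $|Z|\le C\delta r^3e^{3m}$. Also $\mathbb P(\rho_o>r)\le Cr^{-3}$ by Corollary~\ref{corvol}. Hence
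\begin{equation}\label{window}
\beta(t)-\beta(e^mt)\le Cr^{-3}+C\delta r^3e^{3m}\qquad\forall t\ge\Theta:=2r+2 .
\end{equation}

The function $(1-\beta)^{1/3}+\beta^{1/3}$ exceeds $1$ on $[\eta/2,\eta]$. Choose $m$ and $r$ large, and then $\delta$ small. Then the right hand side of \eqref{window} is less than $\eta/2$, and \eqref{nosplit}--\eqref{window} exclude $\beta(t)\in[\eta/2,\eta]$ for all $t\ge\Theta$. The sequence $\beta(e^{jm}\Theta)$, $j\ge0$, decreases to zero in steps shorter than $\eta/2$ and avoids that interval. So $\beta(\Theta)<\eta/2$.
\end{proof}

\begin{Lemma}\label{lemembed}
Let $k\ge1$, $\eps>0$ and $\delta\le\delta(k,\eps)$. For any $o$, $r$ and $q_1,\dots,q_k\in B(o,r)$ there are $z_1,\dots,z_k\in\R^3$ with
\[
\big||z_j-z_l|-\rho(q_j,q_l)\big|\le\eps r\qquad\forall j,l .
\]
\end{Lemma}

\begin{proof}
By scaling, let $r=1$. We have $|B(o,1)|\ge4$. By Lemma~\ref{lemoverlap} with $\eta=1/k$, the set $\bigcap_jB(q_j,\Theta)$ has volume at least $3$. By \eqref{uniform} it contains a point $y$, distinct from the $q_j$, at which all $e_{q_j}$ and $e_{q_jq_l}$ are at most $C(k)\delta^{1/3}$.

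Put $a_j=\rho_{q_j}(y)\le\Theta$. Choose unit vectors $n_j\in T_yN\cong\R^3$ with $|n_j-\nabla\rho_{q_j}(y)|=e_{q_j}(y)$, and let $z_j=a_jn_j$. Since the $n_j$ are unit vectors,
\[
|z_j-z_l|=|a_jn_l-a_ln_j| .
\]
The right hand side differs from $\rho(q_j,q_l)$ by at most $e_{q_jq_l}+\Theta(e_{q_j}+e_{q_l})$, evaluated at $y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propconv}]
Proof of (i). Lemma~\ref{lemembed} with $k=3$ gives, uniformly on $N_i$,
\begin{equation}\label{triangle}
\rho(p,q)\le(1+o(1))\big(\rho(p,y)+\rho(y,q)\big).
\end{equation}
Fix $r>\eps>0$. Let $q_1=o_i,\dots,q_k$ be a maximal subset of $B(o_i,r)$ on which the mutual values of $\rho$ exceed $\eps$. By \eqref{triangle}, the balls $B(q_j,\eps/4)$ are disjoint and lie in $B(o_i,2r)$. So $k\le C(r/\eps)^3$.

Take $z_j$ from Lemma~\ref{lemembed}, with $z_1=0$ and error at most $\eps$. Send $q\in B(o_i,r)$ to $z_j$, where $j$ is the first index with $\rho(q,q_j)\le\eps$. By \eqref{triangle} this map has distortion at most $4\eps$ for large $i$. Letting $r\to\infty$ and $\eps\to0$ slowly, we obtain $F_i$.

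Let $m$ be any weak limit of $(F_i)_*dv_{h_i}$. If $F_i(q_i)\to z$, the preimage of the Euclidean ball $B_r(z)$ lies between $B(q_i,r-o(1))$ and $B(q_i,r+o(1))$. By Corollary~\ref{corvol}, $m(B_r(z))=4\pi r^3/3$ for all $r$. This applies to every $z\in\operatorname{supp}m$, so $m\le dz$ by differentiation of measures. It also applies to $z=0$, so $m=dz$.

Proof of (ii). Along a subsequence, the images of $w_i\,dv_{h_i}$ and $\Delta w_i\,dv_{h_i}$ converge weakly to $\tilde w\,dz$ and $f\,dz$, with $\tilde w,f\in L^\infty(\R^3)$. Suppose that $F_i(q_i)\to z$. By Corollary~\ref{corvol} we may replace $|\nabla\rho_{q_i}|^2$ by $1$ in \eqref{mean}, and $\int_{B(q_i,\eps)}\rho_{q_i}^{-1}\le C\eps^2$. Hence, for each $r>0$,
\[
w_i(q_i)\to w(z):=\frac3{4\pi r^3}\int_{B_r(z)}\tilde w-\frac1{4\pi}\int k_r(|z-z'|)f(z')\,dz' .
\]
So $w$ is continuous and independent of $r$, the stated uniform convergence holds, and $\tilde w=w$ a.e. Divide the last identity by $r^2$ and let $r\to0$ in the sense of distributions. This gives $\Delta w=f$.
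\end{proof}

\section{Lower bound for $\mu$ and proof of Theorem~\ref{thmflow}}\label{secentropy}

\begin{Proposition}[Lower bound for $\mu$]\label{propmu}
For each $\eta>0$ there is $\tau_0>0$ such that, for $\delta\le\delta(\eta)$:
\begin{itemize}
\item[\rm(i)] $\mu(g,\tau)\ge-\eta$ for $0<\tau\le\tau_0$;
\item[\rm(ii)] $\mu(g,\tau)\ge\ell(\max\{\tau,2/9\})-\eta$ for $0<\tau\le1$;
\item[\rm(iii)] every smooth $u>0$ with $\int u\,dv_g=1$ satisfies
\begin{equation}\label{lsi}
\int_Mu\log(Vu)\,dv_g\le\frac15\int_M\frac{|\nabla u|^2}u\,dv_g .
\end{equation}
\end{itemize}
\end{Proposition}

\begin{proof}
Let $\delta_i\to0$, let $\tau_i\in(0,1]$ tend to $\tau\in[0,1]$, and suppose that $\mu_i=\mu(g_i,\tau_i)$ is bounded above. In this proof constants may depend on that bound. With the convention $\mu(g_0,0)=0$, we claim that
\begin{equation}\label{claim}
\liminf\mu_i\ge\mu(g_0,\tau).
\end{equation}
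In view of \eqref{musphere}, this implies (i) and (ii) by contradiction.

A minimizer $\phi_i>0$ satisfies
\begin{equation}\label{EL}
-4\tau_i\Delta_{g_i}\phi_i=\phi_i\big(\log\phi_i^2+3+\mu_i-6\tau_i\big).
\end{equation}
Let $m_i=\phi_i(o_i)$ be its maximum. Then $-\tau_i\Delta\phi_i\le\Lambda_i\phi_i$ with $\Lambda_i=C(1+\log_+m_i)\ge1$. Thus $\phi_i\le e\cdot e^{t\Delta}\phi_i$ for $t=\tau_i/\Lambda_i$, and Proposition~\ref{propbasic}(ii) gives $m_i\le C\Lambda_i^{3/4}$. So $m_i\le C$. At $o_i$, equation \eqref{EL} gives $\log m_i^2+3+\mu_i\ge0$. Hence $m_i\ge c$, and we may assume $\mu_i\to\mu_\infty\in\R$.

Choose $x_i$ with $G(x_i,o_i)\le C$, and set
\[
\psi_i=1/G_{x_i},\qquad h_i=\tau_i^{-1}G_{x_i}^4\,g_i .
\]
By Proposition~\ref{propbasic}(iii), $\psi_i\le C$ and $\psi_i(o_i)\ge c$. Conformal covariance gives
\[
-\Delta_{h_i}\psi_i=\tfrac34\tau_i\psi_i^5,\qquad
-\Delta_{h_i}(\psi_i\phi_i)=\tau_i\psi_i^5L_{g_i}\phi_i .
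\]
The right hand sides are bounded, so Proposition~\ref{propconv} applies to $\psi_i$ and to $\psi_i\phi_i$.

The limit $\psi$ of $\psi_i$ is a bounded positive solution of $-\Delta\psi=\frac34\tau\psi^5$ on $\R^3$. Put $\bar h=\psi^4|dz|^2$. If $\tau=0$, then $\psi$ is constant and $\bar h$ is Euclidean. If $\tau>0$, then $\psi$ is a standard bubble by \cite{CGS}, and $\tau\bar h$ is the unit sphere minus a point. Since $\psi>0$, the functions $\phi_i$ converge too. Their limit $\phi\ge0$ is bounded and satisfies $\phi(0)=\lim m_i>0$ and
\[
-4\Delta_{\bar h}\phi=\phi(\log\phi^2+3+\mu_\infty-6\tau),\qquad
a^2:=(4\pi)^{-3/2}\int\phi^2dv_{\bar h}\in(0,1].
\]
If $\tau>0$, the missing point is removable. Multiply the equation by $\phi$ and integrate. For $\tau=0$ this is justified by cutoffs, because $\phi\in L^2$ and $\phi^2\log\phi^2\le C\phi^2$. We find
\begin{equation}\label{chain}
\mu(g_0,\tau)\le\W(\bar h,\phi/a,1)=\mu_\infty+\log a^2\le\mu_\infty ,
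\end{equation}
which proves \eqref{claim}.

Proof of (iii). Inequality \eqref{lsi} says that $\mu(g,1/5)$ is attained by a constant. If this fails along a sequence $\delta_i\to0$, apply the above with $\tau_i=1/5$ and nonconstant $\phi_i$. Testing with constants gives $\mu_i\le\ell(1/5)=\mu(g_0,1/5)$. So equality holds throughout \eqref{chain}, and $\phi$ is constant. The equation for $\phi$ then shows that $\log m_i^2+3+\mu_i-6/5\to0$.

Write \eqref{EL} as $-\Delta\phi_i=f_i(\phi_i)$, with $f_i(t)=\frac54t(\log t^2+3+\mu_i-6/5)$. Then $f_i'\le\frac52+o(1)$ on $(0,m_i]$. If $\bar\phi_i$ is the mean of $\phi_i$, Proposition~\ref{propbasic}(i) gives
\[
3\int(\phi_i-\bar\phi_i)^2\le\int\big(f_i(\phi_i)-f_i(\bar\phi_i)\big)(\phi_i-\bar\phi_i)
\le\big(\tfrac52+o(1)\big)\int(\phi_i-\bar\phi_i)^2 .
\]
So $\phi_i$ is constant for large $i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmflow}]
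Let $g(t)$, $0\le t<T$, be the maximal Ricci flow with $g(0)=g$. Since $(\partial_t-\Delta)R=2|\Ric|^2\ge\frac23R^2$, we have $T\le1/4$ and
\begin{equation}\label{Rmin}
\frac6{1-4t}\le\min_MR(\cdot,t)\le\frac3{2(T-t)} .
\end{equation}

We use the following result of Perelman (\cite[\S4, \S11.2]{P1}, \cite[\S1]{P2}; see also \cite{KL}). A suitable blowup at time $T$ is a $\kappa$-solution, and the asymptotic soliton of a three-dimensional $\kappa$-solution is a finite quotient of the round $S^3$ or of the round $S^2\times\R$. By a diagonal argument there are $t_j\to T$ and $\tau_j\to0$ such that $\tau_j^{-1}g(t_j)$ converges smoothly, with suitable base points, to such a soliton, normalized by $\Ric+\nabla^2f=\frac12g$.

Transplanting $e^{-f/2}$ with a cutoff, we see that $\limsup\mu(g(t_j),\tau_j)$ is at most the entropy of the soliton. This entropy is $\nu_0$ for $S^3$, and at most $\log2-1=-0.306\ldots$ in all other cases. On the other hand, with $\sigma_j=t_j+\tau_j\to T$, Proposition~\ref{propmu}(ii) gives
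\[
\mu(g(t_j),\tau_j)\ge\mu(g,\sigma_j)\ge\ell(\max\{\sigma_j,2/9\})-\tfrac1{200}.
\]
Hence the soliton is $S^3$ and $T\ge2/9$. In particular $M\cong S^3$, and $g(t_j)$ has positive Ricci curvature for large $j$. By Hamilton's theorem \cite{Ha}, the flow shrinks to a round point.

It remains to estimate $T$. Let $u$ solve $-\partial_tu=\Delta u-Ru$ on $[0,t_j]$, with $u(t_j)$ constant and of total mass one. Put $\tau=\sigma_j-t$, write $u=(4\pi\tau)^{-3/2}e^{-f}$, and set
\[
\W(t)=\W(g(t),e^{-f/2},\tau),\qquad \F(t)=\int(|\nabla f|^2+R)\,u\,dv_{g(t)} .
\]
Perelman's formulas
\[
\F'=2\int|\Ric+\nabla^2f|^2u,\qquad \W'=2\tau\int\Big|\Ric+\nabla^2f-\frac g{2\tau}\Big|^2u
\]
show that $(\tau^2\F-\frac32\tau)'=\tau\W'\le\sigma_j\W'$. As $j\to\infty$ we have $\W(t_j)\to\nu_0$ and $\tau_j^2\F(t_j)\to0$. Write $\F(0)=6+I$, where $I=\int|\nabla u|^2/u$ at $t=0$. Integrating over $[0,t_j]$, we get
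\begin{equation}\label{Test}
\tfrac32-6\sigma_j\le\sigma_jI+\nu_0-\W(0)+o(1).
\end{equation}
By monotonicity and \eqref{lsi},
\begin{align*}
\nu_0+o(1)\ge\W(0)&=\ell(\sigma_j)+\tfrac32\log(1-\delta)+\sigma_jI-\int u\log(Vu)\,dv_g\\
&\ge\nu_0-C\delta+(\sigma_j-\tfrac15)I .
\end{align*}
Since $T\ge2/9>1/5$, both $I$ and $\nu_0-\W(0)$ are at most $C\delta+o(1)$. Now \eqref{Test} gives $\frac32-6T\le C\delta$.
\end{proof}

\section{Energy estimate and proof of Theorem~\ref{thmmain}}\label{secenergy}

We write $d_t$, $B_t$, $v_t$ for the distance, the open balls and the volume of $g(t)$. We use the entropy form of Perelman's pseudolocality theorem \cite[\S3]{LNN}: for each $\eps>0$ there is $\eta>0$ such that, if a closed manifold has $R\ge0$ and $\mu(g,\tau)\ge-\eta$ for all $\tau\le2r^2$, then its Ricci flow satisfies $|\Rm|\le\eps/t$ on $(0,r^2]$.

Let $\eps>0$ be small; it will be fixed below in terms of $\alpha$. By Proposition~\ref{propmu}, there is $t_1=t_1(\eps)\le1/16$ such that, for $\delta\le\delta(\eps)$ and $0<t\le2t_1$,
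\begin{equation}\label{pseudo}
|\Rm|\le\frac\eps t,\qquad|\nabla\Rm|\le\frac{C\eps}{t^{3/2}},\qquad v_t(B_t(x,\sqrt t))\ge c\,t^{3/2}.
\end{equation}
The second bound is Shi's estimate and the third is Perelman's noncollapsing. The constants $C,c$ do not depend on $\eps$. Since $\eps$ is small,
\begin{equation}\label{dist}
(t/s)^{1/4}d_t\le d_s\le(s/t)^{1/4}d_t\qquad\text{for }0<t\le s\le2t_1 .
\end{equation}
Define
\[
D=\Ric-\frac{2g(t)}{1-4t},\qquad A(y)=\int_0^{t_1}|D|(y,s)\,ds,\qquad m=v_{t_1}.
\]
The rescaled metrics $\bar g(t)=g(t)/(1-4t)$ satisfy $\partial_t\bar g=-2D/(1-4t)$. Therefore
\begin{equation}\label{compare}
e^{-2A}\bar g(t)\le g\le e^{2A}\bar g(t)\qquad\text{for }0\le t\le t_1 .
\end{equation}

\begin{Proposition}[Energy estimate]\label{propenergy}
We have
\begin{gather}
\int_0^{t_1}\!\!\int_M|D|^2\,dm\,ds\le C(\eps)\,\delta,\label{energy}\\
m\{A>\lambda+1\}\le C\eps\;m\{A>\lambda\}\qquad\forall\lambda>0 .\label{goodlambda}
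\end{gather}
\end{Proposition}

Both statements come from the following lemma. Let $z=\tr D=R-6/(1-4t)$, which is nonnegative by \eqref{Rmin}.

\begin{Lemma}\label{lemlocal}
For $x\in M$, $0<t\le t_1$ and $L\ge1$,
\[
\int_0^t\!\!\int_{B_t(x,L\sqrt t)}|D|^2(y,s)\,dv_t(y)\,ds\le C(L)\,t^{3/2}z(x,2t).
\]
\end{Lemma}

\begin{proof}
We have $z(\cdot,0)=0$ and $(\partial_t-\Delta)z=2|D|^2+8z/(1-4t)\ge2|D|^2$. If $\mathcal K$ is the heat kernel of the flow, Duhamel's formula gives
\[
z(x,2t)\ge2\int_0^t\!\!\int_M\mathcal K(x,2t;y,s)\,|D|^2(y,s)\,dv_s(y)\,ds .
\]
By \cite[\S9.5]{P1}, $\mathcal K(x,2t;y,s)\ge(4\pi(2t-s))^{-3/2}e^{-l}$, where $l$ is the reduced distance. It satisfies $l\le\frac12\int_s^{2t}(R+|\dot\gamma|^2)$ for every path $\gamma$ with $\gamma(s)=y$ and $\gamma(2t)=x$.

Let $y\in B_t(x,L\sqrt t)$ and $s\le t$. Take $\gamma$ constant on $[s,t]$ and equal to a minimizing $g(t)$-geodesic on $[t,2t]$. Then $l\le C(L)+\frac12\int_s^tR(y,\cdot)$. Since $R>0$ and $dv_s=\exp(\int_s^tR)\,dv_t$, we conclude that $\mathcal K\,dv_s\ge C(L)^{-1}t^{-3/2}dv_t$ on this ball.
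\end{proof}

\begin{proof}[Proof of Proposition~\ref{propenergy}]
By \eqref{Rmin} and Theorem~\ref{thmflow}, there is $x$ with $z(x,2t_1)\le C\delta$. Since $m(M)\le2\pi^2$, the last bound in \eqref{pseudo} gives $\operatorname{diam}g(t_1)\le C(\eps)$. Lemma~\ref{lemlocal} with $t=t_1$ now yields \eqref{energy}.

For \eqref{goodlambda}, let $E=\{A>\lambda+1\}$. For $x\in E$ choose $t=t(x)\in(0,t_1)$ with
\[
\int_t^{t_1}|D|(x,s)\,ds=\lambda+\tfrac12 ,
\]
and set $B_x=B_t(x,\sqrt t)$ and $B_x^*=B_t(x,3\sqrt t)$. For $y\in B_x^*$, \eqref{pseudo} and \eqref{dist} give
\[
\int_t^{t_1}\Big\{\big||D|(y,s)-|D|(x,s)\big|+|R(y,s)-R(x,s)|\Big\}ds
\le C\eps\int_t^\infty\frac{t^{1/4}}{s^{5/4}}\,ds\le\frac14 .
\]
This has three consequences. First, $B_x\subset\{A>\lambda\}$. Second, $dm/dv_t=\exp(-\int_t^{t_1}R)$ varies by at most a factor $2$ on $B_x^*$. Third, $\int_0^t|D|\,ds>\frac14$ on $E\cap B_x^*$.

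By the third fact, the Cauchy--Schwarz inequality, Lemma~\ref{lemlocal} and \eqref{pseudo},
\[
v_t(E\cap B_x^*)\le Ct^{5/2}z(x,2t)\le C\eps\,t^{3/2}\le C\eps\,v_t(B_x).
\]
By the second, $m(E\cap B_x^*)\le C\eps\,m(B_x)$.

Vitali's selection gives disjoint balls $B_{x_j}$ such that each $B_x$ meets some $B_{x_j}$ with $t(x)\le2t(x_j)$. By \eqref{dist}, this implies $x\in B_{x_j}^*$. Hence
\[
m(E)\le\sum_jm(E\cap B_{x_j}^*)\le C\eps\sum_jm(B_{x_j})\le C\eps\,m\{A>\lambda\}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmmain}]
Fix $\eps$ so that the constant $C\eps$ in \eqref{goodlambda} is at most $\frac12e^{-2\alpha}$. By \eqref{energy}, $m\{A>1\}\le\int A^2dm\le C_\alpha\delta$. Iterating \eqref{goodlambda} and using $\alpha\ge2$, we get
\begin{equation}\label{expA}
\int_M(e^{2A}-1)^\alpha\,dm\le C_\alpha\int_MA^2\,dm+\sum_{j\ge1}e^{2\alpha(j+1)}m\{A>j\}\le C_\alpha\delta .
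\end{equation}

By \eqref{energy} there is $t_*\in[t_1/2,t_1]$ such that $\bar g=\bar g(t_*)$ satisfies
\[
\|\Ric_{\bar g}-2\bar g\|_{L^2(\bar g)}^2\le C_\alpha\delta .
\]
The diameter of $\bar g$, its inverse injectivity radius and each derivative of its curvature are bounded in terms of $\alpha$. By Cheeger--Gromov compactness and $M\cong S^3$, the metric $\bar g$ tends smoothly to $g_0$ modulo diffeomorphisms as $\delta\to0$. By Ebin's slice theorem \cite{Eb}, there is a diffeomorphism $\Phi$ with
\[
\Phi^*\bar g=g_0+k,\qquad\operatorname{div}_{g_0}k=0,\qquad\|k\|_{C^2}\to0\ \text{ as }\delta\to0 .
\]
Let $P$ be the linearization of $\Ric-2g$ at $g_0$. Put $f=\tr k$, and denote trace-free parts by ${}^\circ$. Since $k$ is divergence free,
\[
\tr Pk=-\Delta f-2f,\qquad(Pk)^\circ=\tfrac12\nabla^*\nabla k^\circ+k^\circ-\tfrac12(\nabla^2f)^\circ .
\]
The number $2$ is not an eigenvalue of $-\Delta$ on $S^3$. Therefore
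\[
\|k\|_{H^2}\le C\|Pk\|_{L^2}\le C_\alpha\sqrt\delta+C\|k\|_{C^2}\|k\|_{H^2},
\]
and so $\|k\|_{L^\infty}\le C\|k\|_{H^2}\le C_\alpha\sqrt\delta$.

By \eqref{compare}, the logarithms of the eigenvalues of $\Phi^*g$ with respect to $g_0$ are bounded in absolute value by $2A\circ\Phi+C_\alpha\sqrt\delta$. Moreover $\Phi_*dv_{g_0}\le C\,dm$. Now \eqref{main} follows from \eqref{expA}.
\end{proof}

\section{Appendix: Two families of examples}

\begin{proof}[Proof of Remark~\ref{remsharp}]
Let $\theta_1,\theta_2,\theta_3$ be a left invariant orthonormal coframe of $(S^3,g_0)$. The Berger metrics
\[
g_\eps=e^{4\eps}\theta_1^2+e^{-2\eps}(\theta_2^2+\theta_3^2),\qquad\eps>0,
\]
have volume $2\pi^2$ and scalar curvature $6-48\eps^2+O(\eps^3)$. So their classes have deficit $\delta\ge7\eps^2$ for small $\eps$. Let $u_\eps^4g_\eps$ be a normalized Yamabe metric. Expand
\[
J(\eps,u):=Q_{g_\eps}(u)/\|u\|^2_{L^6(g_\eps)}=J_0(u)+\eps J_1(u)+\eps^2J_2(u)+O(\eps^3).
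\]
On sets where $\|u\|_{H^1}$ and $\|u\|_{L^6}^{-1}$ are bounded, the expansion is uniform and the $J_k$ are bounded in $C^2$.

Call $U$ a bubble if $U^4g_0$ is a unit round metric. Then $J_1(U)=0$, since Einstein metrics are critical for the normalized total scalar curvature. By \cite{BE}, $J_0(u_\eps)\ge S+cd^2$, where $d$ is the $H^1$ distance from $u_\eps$ to the multiples of bubbles. Thus $-S\delta\ge cd^2-C\eps d-C\eps^2$. It follows that $\delta\le C\eps^2$, and that $\|u_\eps-U_\eps\|_{H^1}\le C\eps$ for some bubble $U_\eps$.

The $U_\eps$ do not concentrate. Suppose that they concentrate at a point $y$ along a sequence. Pull $g_\eps$ back by a smooth family of diffeomorphisms, starting at the identity and fixing $y$, so that $g_\eps(y)=g_0(y)$. The preceding paragraph still applies, and the new bubbles still concentrate at $y$. Now $J_1'(U_\eps)\to0$ in $H^{-1}$ and $J_2(U_\eps)\to0$. Indeed, the scale invariant terms of $J_1,J_2$ have continuous coefficients vanishing at $y$, and $U_\eps\to0$ in $L^2$. Hence $J(\eps,u_\eps)\ge S-o(\eps^2)$, contradicting $\delta\ge7\eps^2$.

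So $U_\eps$ converges along a sequence, and elliptic estimates give $\|u_\eps-U_\eps\|_{C^2}\le C\eps$. After convergent M\"obius transformations, the Yamabe metrics take the form $\gamma_\eps=g_0+\eps k_\eps$, with $k_\eps\to k$ uniformly. The tensor $\partial_\eps g_\eps|_{\eps=0}$ is nonzero, trace free and divergence free. Hence it is not of the form $\mathcal L_Xg_0+fg_0$ with $X\in H^1$. By M\"obius invariance, neither is $k$.

Suppose that $\|\Phi_\eps^*\gamma_\eps-g_0\|_{L^2}=o(\eps)$ along a subsequence. Then $\|\Phi_\eps^*g_0-g_0\|_{L^2}\le C\eps$. Friesecke, James and M\"uller~\cite{FJM} proved that, on a ball, the $L^2$ distance of a gradient from one fixed rotation is controlled by its $L^2$ distance from the rotation group. Apply this to the one-homogeneous extension of $\Phi_\eps$ to $\R^4$. After composing with an isometry, we get $\Phi_\eps=\mathrm{id}+\eps X_\eps$ with $X_\eps$ bounded in $H^1(S^3,\R^4)$. A weak limit $X$ is tangent to $S^3$, and passing to the limit in $(\Phi_\eps^*\gamma_\eps-g_0)/\eps$ gives $k+\mathcal L_Xg_0=0$. This contradiction, together with $\delta\le C\eps^2$, proves the remark.
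\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmcollapse}]
Let $\Gamma$ be a Schottky group of rank two acting on $S^3$ whose limit set has Hausdorff dimension $1/2$, and let $\Omega$ be its domain of discontinuity. The closed manifold $X=\Omega/\Gamma$ carries a scalar flat metric $h_0$ in its conformal class \cite{Na}. It is not Ricci flat, since $\pi_1(X)$ maps onto a nonabelian free group. By Fischer and Marsden~\cite{FM}, the scalar curvature map is then a submersion at $h_0$. So there is a continuous family of metrics $h_s$, tending to $h_0$ in $C^3$ as $s\to0$, with $R_{h_s}\equiv s$.

Identify $\Gamma$ with a free subgroup of finite index in $SL_2(\mathbb Z)$. Let $\Gamma_j$ be the kernel of reduction modulo the $j$-th prime, and let $n_j\to\infty$ be its index. By the theorems of Selberg~\cite{Se} and Brooks~\cite{Br}, the covers $X_j=\Omega/\Gamma_j$ satisfy $\lambda_1\ge c$, and consequently $\operatorname{diam}X_j\le C\log n_j$. With any base points they subconverge to $\Omega$.

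Put $y=(1-\delta)Y_0$, and choose $s_j\asymp n_j^{-2/3}$ so that $s_j\operatorname{vol}(X_j,h_{s_j})^{2/3}=y$. Let $u_j>0$ be a Yamabe minimizer on $(X_j,h_{s_j})$ with $\|u_j\|_{L^6}=1$:
\[
-8\Delta u_j+s_ju_j=Y_ju_j^5,\qquad0<Y_j\le y .
\]
Its mean $\bar u_j$ tends to zero, and $\|u_j-\bar u_j\|_{H^1}\le C$ by the spectral gap.

We claim that $\max u_j\to0$. Otherwise take a limit at the maximum points, after rescaling if the maxima are unbounded. We obtain a solution $u\not\equiv0$ of $-8\Delta u=Y_\infty u^5$ with $Y_\infty\le y$ and $\|u\|_{L^6}\le1$. It lies either in $H^1(\Omega,h_0)$ or in $\dot H^1(\R^3)$. Both manifolds are complete, scalar flat and conformal to domains of $S^3$. Hence
\[
Y_0\|u\|_{L^6}^2\le8\int|\nabla u|^2=Y_\infty\|u\|_{L^6}^6,
\]
which is impossible since $y<Y_0$.

Testing the equation with $u_j-\bar u_j$ gives
\[
8c\int(u_j-\bar u_j)^2\le5y\,(\max u_j)^4\int(u_j-\bar u_j)^2 .
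\]
So $u_j$ is constant for large $j$. Thus $g_j=\frac16s_jh_{s_j}$ is a normalized Yamabe metric on $X_j$ with deficit $\delta$. It has $\lambda_1(g_j)\ge cn_j^{2/3}$ and $\operatorname{diam}(g_j)\le Cn_j^{-1/3}\log n_j$.
\end{proof}

\end{document}
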